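\documentclass[a4paper]{amsproc}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{Remark}{Remark}

\newcommand{\UU}{\mathbf{U}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\vol}{\operatorname{vol}}

\title{Commensurated subgroups of higher rank lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a commensurated subgroup of an irreducible lattice in a semisimple Lie group of real rank at least two is finite or has finite index, which settles the Margulis--Zimmer problem for these lattices.
\end{abstract}

\maketitle

\section{Introduction}

Two subgroups of a group are \textit{commensurable} if their intersection has finite index in each of them. A subgroup $\Lambda\le\Gamma$ is \textit{commensurated} if it is commensurable with all its conjugates. Every element of $\Gamma$ then induces a \textit{virtual automorphism} of $\Lambda$, that is, an isomorphism between two of its finite index subgroups. By a \textit{higher rank lattice} we mean an irreducible lattice in a connected linear semisimple real Lie group without compact factors and of real rank at least two.

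By Margulis' normal subgroup theorem \cite{Ma}, a normal subgroup of a higher rank lattice is finite or has finite index. In the late 1970s Margulis and Zimmer asked whether this remains true for commensurated subgroups. Their question also concerns $S$-arithmetic groups, where one has to allow examples like $SL(n,\ZZ)\le SL(n,\ZZ[1/p])$. See \cite{SW} for its history and \cite{BFML} for its relation to the Greenberg--Shalom problem.

Venkataramana \cite{Ve} gave a positive answer for a class of non-cocompact arithmetic groups, and Shalom and Willis \cite{SW} gave one for $S$-arithmetic Chevalley groups. Both works rely on unipotent elements, and the second also on bounded generation. Neither is available in a cocompact lattice (see \cite{CRRZ} for bounded generation), and we know of no cocompact higher rank lattice for which the question had been answered. We answer it for all higher rank lattices.

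\begin{Theorem}[Main theorem]\label{main}
Every commensurated subgroup of a higher rank lattice is finite or has finite index.
\end{Theorem}

In particular, if a higher rank lattice acts on a connected locally finite graph, then all vertex stabilizers are finite or all orbits are finite. In the presence of property (T) we obtain more, namely the outer commensurator-normalizer property of \cite{SW}.

\begin{Theorem}\label{outer}
Let $\Gamma\le G$ be a higher rank lattice, where $G$ has property (T). The image of any homomorphism from $\Gamma$ to a second countable, totally disconnected, locally compact group normalizes a compact open subgroup.
\end{Theorem}

\begin{Theorem}\label{Sarith}
Let $k$ be a number field and $\mathbf{G}$ a simply connected, absolutely almost simple $k$-group with $\sum_{v\mid\infty}\operatorname{rank}_{k_v}\mathbf{G}\ge2$. Let $S$ be a finite set of places containing the set $S_\infty$ of archimedean ones, and let $\Gamma\le\mathbf{G}(k)$ be $S$-arithmetic. Then every infinite commensurated subgroup of $\Gamma$ is $S'$-arithmetic for some $S_\infty\subseteq S'\subseteq S$.
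\end{Theorem}

We do not settle the question for $S$-arithmetic groups of total archimedean rank at most one, or over function fields.

Our argument shares the distinction between bounded and unbounded automorphisms with the method of Weiss Behar and Zalaznik \cite{WZ} for compact $p$-adic groups. They extend a virtual endomorphism to an automorphism of an ambient locally compact group, and show that an invariant open normal subgroup can exist only if this automorphism is bounded. A key step is that the character by which automorphisms scale Haar measure has to be trivial. Here the ambient group is the Schlichting completion, and a cocycle plays a role similar to that of the character. We show that the rate at which a flow in $G$ moves compact open subgroups is also the rate at which it scales the Haar measure of a certain random closed subgroup. Ratios of such measures are rational numbers. In higher rank, a real flow cannot produce them at a non-zero rate.

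The first of these two statements is a version for cocycles of a theorem of Baumgartner and Willis \cite{BW}, which expresses the scale of an automorphism through its contraction group. Its proof uses index computations familiar from topological entropy \cite{GV}. The plan of showing that all exponents vanish and then applying property (T) is the one used for Zimmer's conjecture by Brown, Fisher and Hurtado \cite{BFH}.

After the preliminaries of \S2, we prove the vanishing result in \S3. It gives Theorem \ref{outer} at once, as we show in \S4. The remaining cases of the main theorem occupy \S5 and \S6. In \S7 we deduce Theorem \ref{Sarith} and compute an example.

\section{Preliminaries}

Until \S7, $\Gamma\le G$ is a higher rank lattice. It is finitely generated, arithmetic and Zariski dense, and its abelianization is finite \cite{Ma}. We write $|\gamma|$ for the word length in $\Gamma$, and $\|g\|$ for the distance by which $g\in G$ moves a base point of the symmetric space.

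\subsection{Bounded virtual automorphisms}

Let $\Lambda$ be a commensurated subgroup of a countable group. The \textit{completion} of the pair \cite{Sc,SW} is the closure $H$ of the image of the group in the permutations of the cosets of $\Lambda$. It is second countable, totally disconnected and locally compact. The stabilizer $U$ of the trivial coset is compact and open, and its preimage is $\Lambda$. The preimage of any compact open subgroup of $H$ is commensurable with $\Lambda$.

More generally, fix any homomorphism from $\Gamma$ to a second countable, totally disconnected, locally compact group $H$, and a compact open subgroup $U\le H$. We omit the homomorphism from the notation. Conjugation by $\Gamma$ scales the Haar measure of $H$ by a character with values in $\RR_{>0}$, which must be trivial. So conjugation gives a unitary representation $\pi$ of $\Gamma$ on $L^2(H)$. We normalize $\vol(U)=1$.

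For compact open subgroups put
\[
d(V,V')=\log[V:V\cap V'],\qquad \ell(\gamma)=d(\gamma U\gamma^{-1},U).
\]
The function $d$ satisfies the triangle inequality, and it is symmetric on subgroups of equal volume. Hence $\ell$ is symmetric and subadditive, and $\ell(\gamma)=O(|\gamma|)$. Moreover $\langle\pi(\gamma)1_U,1_U\rangle=e^{-\ell(\gamma)}$.

The following proposition collects known facts.

\begin{Proposition}\label{bounded}
For a subgroup $\Gamma'\le\Gamma$ the following are equivalent:
\begin{enumerate}
\item $\ell$ is bounded on $\Gamma'$;
\item $\Gamma'$ normalizes a compact open subgroup of $H$;
\item $\pi$ has a non-zero $\Gamma'$-invariant vector.
\end{enumerate}
They hold for $\Gamma'=\langle\gamma\rangle$ whenever $\ell(\gamma^n)=o(n)$.
\end{Proposition}

\begin{proof}
Bergman and Lenstra \cite{BL} proved that if a group of automorphisms moves a subgroup only to subgroups commensurable with it, with bounded indices, then it preserves a subgroup commensurable with it. Applying this to $U$ and taking the closure gives $(1)\Rightarrow(2)$. The implication $(2)\Rightarrow(3)$ is clear.

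Let $\varphi$ be a $\Gamma'$-invariant unit vector. The function $h\mapsto\langle\varphi(h^{-1}\,\cdot),\varphi\rangle$ is continuous, vanishes at infinity and is invariant under conjugation by $\Gamma'$. So the set where its absolute value is at least $1/2$ is a compact invariant neighbourhood of $1$. This set contains a compact open subgroup $V$ and is covered by finitely many cosets of $V$. Thus $d(\gamma V\gamma^{-1},V)$ is bounded on $\Gamma'$, which gives (1).

Finally, M\"oller's formula for Willis' scale \cite{Mo} states that
\[
\lim_n \ell(\gamma^n)/n=\min_V d(\gamma V\gamma^{-1},V).
\]
If this is zero, then $\gamma V\gamma^{-1}\subseteq V$ for some $V$. The two groups have the same volume, so they are equal.
\end{proof}

\begin{Corollary}\label{nst}
Let $H$ be the completion of $(\Gamma,\Lambda)$. If $\pi$ has a non-zero $\Gamma$-invariant vector, then $\Lambda$ is finite or has finite index.
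\end{Corollary}

\begin{proof}
By Proposition \ref{bounded}, $\Lambda$ is commensurable with a normal subgroup of $\Gamma$. Apply the normal subgroup theorem.
\end{proof}

\subsection{Fields of subgroups}

For a closed subgroup $W\le H$ and compact open subgroups $V,V'$ put
\[
\sigma_W(V,V')=\log\frac{[W\cap V:W\cap V\cap V']}{[W\cap V':W\cap V\cap V']}.
\]
This is the logarithm of the ratio between the volumes of $W\cap V$ and $W\cap V'$ for a left Haar measure of $W$. Therefore
\begin{equation}\label{add}
\sigma_W(V,V'')=\sigma_W(V,V')+\sigma_W(V',V'').
\end{equation}
The numerator above is the number of cosets of $V\cap V'$ in $V$ which meet $W$. So the numerator is at most $e^{d(V,V')}$, and likewise the denominator is at most $e^{d(V',V)}$. Since these cosets are compact and open, we also get:
\begin{itemize}
\item[($*$)] If $W$ is the intersection of a decreasing sequence of closed subgroups $W_i$, or the closure of the union of an increasing one, then the numerator and the denominator for $W_i$ converge to those for $W$.
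\end{itemize}

Let $X=G/\Gamma$ with its invariant probability measure. We write $\int f$ for the integral over $X$, and $(gf)(x)=f(g^{-1}x)$. A \textit{field} is a Borel map $V$ from $G$ to the Chabauty space of closed subgroups of $H$ such that
\[
V(y\gamma)=\gamma^{-1}V(y)\gamma\qquad(y\in G,\ \gamma\in\Gamma).
\]
The group $G$ acts on fields by $(gV)(y)=V(g^{-1}y)$. Countable intersections, closures of increasing unions and indices are taken pointwise, and they commute with this action. Indices are invariant under conjugation, so $d$ and $\sigma$ turn fields into functions on $X$.

Choose a Borel fundamental domain $\mathcal F\ni1$, and define $\gamma(y)\in\Gamma$ by $y\in\mathcal F\gamma(y)$. If $\Gamma$ is cocompact, we take $\mathcal F$ relatively compact. In general, by Shalom \cite[\S2]{Sh}, it can be chosen so that $\int_{\mathcal F}|\gamma(gy)|^2dy<\infty$ for all $g\in G$. Put
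\[
\UU(y)=\gamma(y)^{-1}U\gamma(y),\qquad D_g=d(g\UU,\UU),\qquad L(g)=\int D_g .
\]
For $y\in\mathcal F$ we have $D_g(y\Gamma)=\ell(\gamma(g^{-1}y))$, so $D_g\in L^2(X)$. Also $D_{gh}\le D_g+gD_h$. Thus $L$ is finite, measurable, symmetric and subadditive, and consequently it is bounded on compact sets. The \textit{drift} of $a\in G$ is
\[
\chi(a)=\lim_{n\to\infty}L(a^n)/n .
\]

Call a field $V$ of compact open subgroups \textit{tame} if $d(V,\UU)$ and $d(\UU,V)$ lie in $L^2(X)$. Translates and finite intersections of tame fields are tame.

We use two facts about the space $L^2_0(X)$ of functions of mean zero. First, by the Howe--Moore theorem and irreducibility, every element generating an unbounded subgroup of $G$ is mixing on $X$ \cite{Zi}. Second, $L^2_0(X)$ has a strong spectral gap: for some $q<\infty$, a dense set of its vectors has matrix coefficients in $L^q(G)$ (see \cite[\S1]{KS} and the references there). Some tensor power of $L^2_0(X)$ therefore embeds in a multiple of the regular representation of $G$ \cite{CHH}. It follows that a discrete non-abelian free subgroup of $G$ has no almost invariant vectors in $L^2_0(X)$.

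\section{Vanishing of the drift}

In this section we show that $L$ grows sublinearly. We first identify the drift with the rate at which the Haar measure of an invariant field is scaled.

Fix $a\in G$ and a tame field $V$. Write
\[
V_n=a^nV,\qquad V_{[i,j]}=\bigcap_{i\le n\le j}V_n,\qquad V_{\ge m}=\bigcap_{n\ge m}V_n,\qquad W(V)=\overline{\bigcup_{m}V_{\ge m}} .
\]
The union is increasing, so $W(V)$ is a field, and $aW(V)=W(V)$.

\begin{Proposition}\label{module}
For every tame $V$ one has $\int\sigma_{W(V)}(a\UU,\UU)=\chi(a)$.
\end{Proposition}

\begin{proof}
Let $W=W(V)$. By \eqref{add} and the invariance of $W$,
\[
\sigma_W(aV,V)-\sigma_W(a\UU,\UU)=a\,\sigma_W(V,\UU)-\sigma_W(V,\UU),
\]
which has integral zero. So it suffices to compute $\int\sigma_W(V_1,V_0)$. Put
\[
f(m)=\int\log[V_{\ge m}:V_{\ge m}\cap V_0],\qquad e(m)=\int\log[V_m:V_m\cap V_0].
\]
Then $f(m)\le e(m)$. Also $e(m)-L(a^m)$ is bounded, by the triangle inequality.

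The field $B=V_{\ge m}$ is compact, so
\[
\sigma_B(V_1,V_0)=\log[B:B\cap V_0]-\log[B:B\cap V_1].
\]
Its integral is $f(m)-f(m-1)$. By ($*$) and dominated convergence, this tends to $\int\sigma_W(V_1,V_0)$, and hence so does $f(m)/m$. It remains to prove that $e(m)-f(m)=o(m)$.

Let $I=V_{[0,m]}$ and $J=V_m\cap V_0$. Then $I\subseteq J\subseteq V_m$ and $B\subseteq V_m$. Since $[B\cap J:B\cap I]\le[J:I]$, we have
\begin{equation}\label{compare}
\log[V_m:J]-\log[B:B\cap J]\ \le\ \log[V_m:I]-\log[B:B\cap I].
\end{equation}
The left side has integral $e(m)-f(m)$. To integrate the right side, put
\[
h_j=\int\log[V_{[1,j]}:V_{[0,j]}],\qquad h_\infty=\int\log[V_{\ge1}:V_{\ge0}].
\]
By ($*$) and dominated convergence, $h_j\to h_\infty$. We have
\[
[V_m:I]=\prod_{i=0}^{m-1}[V_{[i+1,m]}:V_{[i,m]}],\qquad
[B:B\cap I]=\prod_{i=0}^{m-1}[V_{\ge i+1}:V_{\ge i}].
\]
As $a$ preserves the measure on $X$, the right side of \eqref{compare} has integral $\sum_{j=1}^m(h_j-h_\infty)$, which is $o(m)$.
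\end{proof}

Higher rank enters in the next proof. The way a commuting action with spectral gap is used to simplify a cocycle is standard (cf. \cite{Sh,Po}).

\begin{Proposition}\label{drift}
$L(g)=o(\|g\|)$ as $g\to\infty$ in $G$.
\end{Proposition}

\begin{proof}
Let $\mathfrak a$ be the Lie algebra of a maximal split torus, and let $\omega_1,\dots,\omega_r\in\mathfrak a$ be the basis dual to the simple roots. Fix $i$, and put $a_s=\exp(s\omega_i)$ and $a=a_1$. We will show that $\chi(a)=0$.

Since $r\ge2$, some root vanishes on $\omega_i$. So the flow $a_s$ commutes with a subgroup locally isomorphic to $SL(2,\RR)$, and hence with a discrete non-abelian free subgroup. Let $\Sigma$ be a finite symmetric generating set of the latter, and let $P=|\Sigma|^{-1}\sum_{g\in\Sigma}g$. By \S2.2, the operator $1-P$ is invertible on $L^2_0(X)$. Let $C$ be the countable group generated by $\Sigma$ and the elements $a_s$ with $s\in\QQ$. It centralizes $a$.

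\textit{Step 1: a $C$-invariant field.} For a finite non-empty set $F\subseteq C$, let
\[
W_F=W\Big(\bigcap_{g\in F}g\UU\Big).
\]
These fields decrease as $F$ grows. Since $C$ centralizes $a$, we have $gW_F=W_{gF}$ for $g\in C$. Hence $W=\bigcap_FW_F$ is a $C$-invariant field. Apply Proposition \ref{module} to each $W_F$, and let $F$ run through a sequence exhausting $C$. By ($*$) and dominated convergence,
\begin{equation}\label{mean}
\int\sigma_W(a\UU,\UU)=\chi(a).
\end{equation}

\textit{Step 2: integer cocycles.} For $g\in C$, the function $\sigma_W(g\UU,\UU)$ takes its values in $\log\QQ_{>0}$. So we can write
\[
\sigma_W(g\UU,\UU)=\sum_{p\text{ prime}}\beta_p(g)\log p,\qquad\beta_p(g):X\to\ZZ .
\]
The bounds on the numerator and the denominator give $\sum_p|\beta_p(g)|\log p\le2D_g$. In particular $\beta_p(g)\in L^2(X)$. By \eqref{add}, the invariance of $W$ and unique factorization,
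\[
\beta_p(gh)=\beta_p(g)+g\beta_p(h)\qquad(g,h\in C).
\]
Thus $g\mapsto\int\beta_p(g)$ is a homomorphism, and $\int\beta_p(a_s)=s\kappa_p$ for $s\in\QQ$, where $\kappa_p=\int\beta_p(a)$. By \eqref{mean}, $\chi(a)=\sum_p\kappa_p\log p$.

\textit{Step 3: every $\kappa_p$ is zero.} Let $s\in\QQ\setminus\{0\}$ and $t=a_s$. Each $g\in\Sigma$ commutes with $t$, so $(1-g)\beta_p(t)=(1-t)\beta_p(g)$. Averaging over $\Sigma$ gives
\[
(1-P)\big(\beta_p(t)-s\kappa_p\big)=(1-t)b
\]
for a real function $b\in L^2_0(X)$. Put $u=(1-P)^{-1}b$. Since $t$ commutes with $P$,
\[
\beta_p(t)-s\kappa_p=u-tu .
\]
The function $\beta_p(t)$ has integer values, so
\[
t\,e^{2\pi iu}=e^{2\pi is\kappa_p}\,e^{2\pi iu}.
\]
But $t$ is mixing, and so its only eigenvalue is $1$. Hence $s\kappa_p\in\ZZ$ for every $s\in\QQ$, which forces $\kappa_p=0$.

We have shown that $L(\exp(s\omega_i))=o(|s|)$ for each $i$. The $\omega_i$ span $\mathfrak a$, and $L$ is subadditive and bounded on compact sets. The Cartan decomposition now gives the assertion.
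\end{proof}

\section{Kazhdan case}

Here $G$ has property (T), as it does whenever it is almost simple. We prove Theorem \ref{outer}. By Corollary \ref{nst}, this also gives the main theorem for such $G$.

\begin{proof}[Proof of Theorem \ref{outer}]
Let $\Pi$ be the representation of $G$ induced from $\pi$. It acts by left translation on the maps $\xi:G\to L^2(H)$ with $\xi(y\gamma)=\pi(\gamma)^{-1}\xi(y)$ and $\int\|\xi\|^2<\infty$. The map $v(y)=1_{\UU(y)}$ is a unit vector. By Jensen's inequality,
\[
\langle\Pi(g)v,v\rangle=\int\vol(g\UU\cap\UU)=\int e^{-D_g}\ \ge\ e^{-L(g)} .
\]
Let $\nu$ be a symmetric, absolutely continuous probability measure on $G$ whose support is a compact neighbourhood of $1$. On the support of $\nu^{*n}$ we have $\|g\|=O(n)$. So Proposition \ref{drift} gives $\langle\Pi(\nu)^nv,v\rangle\ge e^{-o(n)}$, and therefore $\|\Pi(\nu)\|=1$.

By property (T), $\Pi$ has a non-zero invariant vector \cite{BHV}. Such a vector is a constant map, and its value is $\Gamma$-invariant. Apply Proposition \ref{bounded}.
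\end{proof}

\section{Cocompact product case}

Throughout this section $\Gamma$ is cocompact and $G$ has at least two simple factors. Now $G$ may lack property (T), and we will use property (T) of the completion instead. For this we need the estimate of \S3 to hold at every point, and not only on average. We obtain it by averaging along a centralizer, as in \cite{BFH}.

\begin{Proposition}\label{uniform}
For every homomorphism $\Gamma\to H$ one has $\ell(\gamma)=o(|\gamma|)$.
\end{Proposition}

\begin{proof}
Let $M(g)=\sup_{x\in X}D_g(x)$. This function is symmetric and subadditive, and $\ell(\gamma)\le M(\gamma)$. It is bounded on compact sets because $\mathcal F$ is relatively compact. Let $c$ be a bound for $M$ on some neighbourhood of $1$. Since $D_b(ux)=d(u^{-1}b\UU,u^{-1}\UU)(x)$, the triangle inequality gives
\begin{equation}\label{lip}
|D_b(ux)-D_b(x)|\le M(u)+M(b^{-1}ub)\qquad(b,u\in G,\ x\in X).
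\end{equation}

Let $G_1$ be a simple factor, $G_2$ the product of the other factors, and $b\in G_1$. Convolve $D_b$ with a continuous probability density supported very close to $1$. By \eqref{lip}, we obtain a continuous function $f$ on $X$ with $D_b\le f+2c$ and $\int f=L(b)$.

Let $T$ be the operator of averaging against a symmetric, continuous, compactly supported probability density on $G_2$. As $G_2$ is connected and ergodic on $X$, the functions $T^{2j}f$ converge to $L(b)$ in $L^2$. They are also equicontinuous. Along $G_1$ this holds because $T$ commutes with $G_1$ and does not increase the supremum norm. Along $G_2$ it follows from the continuity of the density. So the convergence is uniform, and there is a compactly supported probability measure $\eta$ on $G_2$ such that
\[
\int_{G_2}D_b(ux)\,d\eta(u)\le L(b)+2c+1\qquad\text{for all }x\in X .
\]
Let $c'$ be a bound for $M$ on the support of $\eta$. Apply \eqref{lip} to $b^n$, which commutes with $G_2$. This gives
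\begin{align*}
D_{b^n}(x)&\le\int_{G_2}D_{b^n}(ux)\,d\eta(u)+2c'\\
&\le\sum_{j=0}^{n-1}\int_{G_2}D_b(ub^{-j}x)\,d\eta(u)+2c'\ \le\ n\,(L(b)+2c+1)+2c'.
\end{align*}

Now take $b=a^m$, where $a=\exp\omega_i$. This element lies in a simple factor, so
\[
\lim_nM(a^n)/n\le(L(a^m)+2c+1)/m .
\]
The right side tends to $0$ as $m\to\infty$, by Proposition \ref{drift}. The Cartan decomposition then gives $M(g)=o(\|g\|)$. Finally, $\|\gamma\|=O(|\gamma|)$.
\end{proof}

For the rest of the section let $H$ be the completion of $(\Gamma,\Lambda)$, where $\Lambda$ is infinite and commensurated. Dividing by the centre, we assume that $G$ is adjoint, so that it is the direct product of its simple factors $G_i$. Since $\Gamma$ is dense in $H$, the group $H$ is compactly generated and unimodular, and $\pi$ extends to $H$.

We need a measure on $\Gamma$ adapted to $U$. Let $s$ run over a finite generating set of $\Gamma$. The double coset $UsU$ contains equally many left and right cosets of $U$, and each left coset meets each right coset in a non-empty open set. So there is a set $T_s\subseteq\Gamma$ which contains $s$ and represents both the left and the right cosets. Let $\mu$ be the average of the uniform measures on the sets $T_s$ and $T_s^{-1}$, mixed with a mass $1/2$ at the identity.

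Then $\mu$ is symmetric, its support is finite and generates $\Gamma$, and its image in $H/U$ is $U$-invariant. For every unitary representation $\tau$ of $H$, the operator $\tau(\mu)$ is therefore positive, and it preserves the space of $U$-fixed vectors and its orthogonal complement.

The next argument follows Shalom's proof of the property (T) half of the normal subgroup theorem \cite{Sh}.

\begin{Proposition}\label{T}
$H$ has property (T).
\end{Proposition}

\begin{proof}
Suppose not. By \cite[Theorem 6.1]{Sh}, $H$ has an isometric action $h\cdot y=\tau(h)y+b(h)$ on a real Hilbert space without almost fixed points. We may assume that $U$ fixes the origin.

We claim that $\Gamma$ has no almost fixed points either. The vector $\bar b=\sum_t\mu(t)b(t)$ is $U$-fixed. By the symmetry of $\mu$,
\[
E(y):=\sum_t\mu(t)\|t\cdot y-y\|^2=E(0)+2\langle(1-\tau(\mu))y,y\rangle-4\langle\bar b,y\rangle .
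\]
Hence $E(y)$ does not increase when $y$ is projected to the $U$-fixed vectors. If $\inf E=0$, there are thus $U$-fixed points which are almost fixed by the support of $\mu$. They are almost fixed by $H$, and this contradiction proves the claim.

So the reduced cohomology $\overline H{}^1(\Gamma,\tau)$ is non-zero, while $\operatorname{Hom}(\Gamma,\RR)=0$. In this situation Shalom's superrigidity theorem \cite[Theorem 4.1]{Sh} provides a non-zero closed $\Gamma$-invariant subspace, without invariant vectors, on which $\tau|_\Gamma$ extends to a continuous representation of $G$ factoring through some $G_i$.

By density this subspace is $H$-invariant. So it contains a non-zero vector fixed by an open subgroup of $U$, and hence by a finite index subgroup of $\Lambda$. By the Howe--Moore theorem, the projection of $\Lambda$ to $G_i$ has compact closure. The Lie algebra of this closure is normalized by the projection of $\Gamma$, which is dense. It is therefore an ideal, and it must be zero because $G_i$ is simple and non-compact. So the projection of $\Lambda$ is finite. Since $\Gamma\to G_i$ is injective, $\Lambda$ is finite, a contradiction.
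\end{proof}

\begin{proof}[Proof of the main theorem for cocompact lattices in products]
The vector $1_U$ is $U$-fixed. By Proposition \ref{uniform},
\[
\langle\pi(\mu)^n1_U,1_U\rangle=\sum_\gamma\mu^{*n}(\gamma)e^{-\ell(\gamma)}\ \ge\ e^{-o(n)} .
\]
So the positive operator $\pi(\mu)$ has norm $1$ on the $U$-fixed vectors. There are thus $U$-fixed unit vectors which are almost invariant under the support of $\mu$, and hence under $H$. By Proposition \ref{T}, $\pi$ has a non-zero invariant vector. Apply Corollary \ref{nst}.
\end{proof}

\section{Non-cocompact case}

We complete the proof of the main theorem. This case needs no new idea: we combine the use of unipotent elements in \cite{Ve,SW} with a theorem of Benoist and Miquel.

Let $\Gamma$ be non-cocompact. By arithmeticity, there is a non-trivial horospherical subgroup $N\le G$ in which $\Delta=\Gamma\cap N$ is a lattice.

\begin{Proposition}\label{unip}
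For every homomorphism $\Gamma\to H$, the group $\Delta$ normalizes a compact open subgroup of $H$.
\end{Proposition}

\begin{proof}
Lubotzky, Mozes and Raghunathan \cite{LMR} proved that $|u^n|=O(\log n)$ for every unipotent $u\in\Gamma$. By Proposition \ref{bounded}, $\ell$ is bounded on every cyclic subgroup of $\Delta$. Being finitely generated and nilpotent, $\Delta$ is a product of finitely many cyclic subgroups. So $\ell$ is bounded on $\Delta$, and Proposition \ref{bounded} applies again.
\end{proof}

\begin{proof}[Proof of the main theorem for non-cocompact lattices]
Assume that $G$ is adjoint and that $\Lambda$ is infinite and commensurated. By Proposition \ref{unip}, $\Delta$ normalizes a subgroup $\Lambda'\le\Gamma$ commensurable with $\Lambda$. The identity component of the Zariski closure of $\Lambda'$ is normalized by $\Gamma$, so it is a normal subgroup of $G$. As $\Gamma$ meets the proper normal subgroups of $G$ trivially, $\Lambda'$ is Zariski dense. For the same reason, $\Delta$ is indecomposable in the sense of \cite{BM}.

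By \cite[Theorem 1.1]{BM}, in real rank at least two, a discrete Zariski dense subgroup containing an indecomposable lattice of a non-trivial horospherical subgroup is itself a lattice. Thus $\Lambda'\Delta$ has finite index in $\Gamma$. Its normal subgroup $\Lambda'$ is infinite, and so has finite index by the normal subgroup theorem.
\end{proof}

\section{$S$-arithmetic case}

We now use the notation of Theorem \ref{Sarith}. Let $G_f=\prod_{v\in S\setminus S_\infty}\mathbf{G}(k_v)$, and let $K\le G_f$ be a compact open subgroup. The group $\Gamma_0=\Gamma\cap K$ is a higher rank lattice in the product of the non-compact archimedean factors.

\begin{proof}[Proof of Theorem \ref{Sarith}]
Let $\Lambda\le\Gamma$ be infinite and commensurated, and let $H$ be the completion of $(\Gamma,\Lambda)$. As in \S6, $\Lambda$ is Zariski dense in $\mathbf{G}$.

We first show that $\Lambda\cap\Gamma_0$ is infinite. Apply to the homomorphism $\Gamma_0\to H$ whichever of Theorem \ref{outer}, Proposition \ref{uniform} and Proposition \ref{unip} is relevant. Together with Proposition \ref{bounded}, this yields an element $\gamma\in\Gamma_0$ of infinite order which normalizes a subgroup $\Lambda'\le\Gamma$ commensurable with $\Lambda$.

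Suppose that $\Lambda\cap\Gamma_0$ is finite. Then $\Lambda'$ meets every compact subset of $G_f$ in a finite set. For $\lambda\in\Lambda'$, all conjugates $\gamma^n\lambda\gamma^{-n}$ lie in $\Lambda'\cap K\lambda K$, so $\lambda$ commutes with a positive power of $\gamma$. Thus $\Lambda'$ centralizes the identity component of the Zariski closure of $\langle\gamma\rangle$. This component has positive dimension, while $\Lambda'$ is Zariski dense and $\mathbf G$ has finite centre. This is a contradiction.

By the main theorem, $\Lambda\cap\Gamma_0$ has finite index in $\Gamma_0$. So the image of $\Gamma_0$ in $H$ is relatively compact, and lies in a compact open subgroup. Replacing $\Lambda$ by the preimage of that subgroup, we may assume that $\Gamma_0\le\Lambda$.

The rest is standard. By strong approximation, the closure $\Omega$ of $\Lambda$ in $G_f$ is open. If $\delta\in\Gamma\cap\Omega$, then $\delta K$ meets $\Lambda$, so $\delta\in\Lambda\Gamma_0=\Lambda$. Hence $\Lambda=\Gamma\cap\Omega$. Every proper open subgroup of $\mathbf{G}(k_v)$ is compact \cite{Pr}. If the projection of $\Omega$ to $\mathbf{G}(k_v)$ is unbounded, it is therefore onto, and then $\Omega\cap\mathbf{G}(k_v)$ is an open normal subgroup, equal to $\mathbf{G}(k_v)$. So $\Omega$ is the product of some of the factors with a compact open subgroup of the others. This says that $\Lambda$ is $S'$-arithmetic.
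\end{proof}

We end with an example which shows what the field $W$ looks like, and why the flow in \S3 has to be real. Take
\[
\Gamma=SL(2,\ZZ[1/p])\le SL(2,\RR)\times SL(2,\QQ_p),\qquad H=SL(2,\QQ_p),\qquad U=SL(2,\ZZ_p).
\]
The constructions of \S2.2 make sense for this lattice, with $\UU(y_\infty,y_p)=y_p^{-1}Uy_p$. The real factor fixes $\UU$, so its drift is zero.

Now let $a=\operatorname{diag}(p^{-1},p)$ in the $p$-adic factor. At $y=1$, the groups $a^n\UU$ are the stabilizers of every second vertex on a line of the Bruhat--Tits tree. The group $\UU_{\ge m}$ is the pointwise stabilizer of a ray in this line, and
\[
W(\UU)(1)=\left\{\begin{pmatrix}u&z\\0&u^{-1}\end{pmatrix}:\ u\in\ZZ_p^\times,\ z\in\QQ_p\right\}.
\]
Conjugation by $a$ multiplies the Haar measure of this group by $p^2$. On the other hand, $[a^nUa^{-n}:a^nUa^{-n}\cap U]=(p+1)p^{2n-1}$ for $n\ge1$. So $\chi(a)=2\log p$, in agreement with Proposition \ref{module}.

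Here $\kappa_p=2$. Step 3 of Proposition \ref{drift} shows only that this number is an integer, because $a$ does not have roots of all orders. This is how the commensurated subgroup $SL(2,\ZZ)$ of infinite index can exist.

\end{document}
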